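\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{{\bf Reed--Muller Codes: Speed of transition\\ and near-optimal gap to capacity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Reed--Muller codes have the optimal scaling exponent $2$ on the binary-input Gaussian channel, and on every other binary-input memoryless symmetric channel except possibly the binary symmetric channel (BSC). A Reed--Muller code of length $N$ whose rate is $N^{-1/2+\delta}$ below capacity has block error probability at most $\exp(-N^{\delta/2})$ under maximum likelihood decoding. Published bounds on the gap were at best inverse polylogarithmic in $N$. On the BSC, we get the same exponent after puncturing an arbitrarily small constant fraction of the coordinates at random.

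The proof deforms the channel towards the BSC at fixed capacity. The information lost by the code then grows at a rate given by the fraction of bits that are neither known nor unknown. A new isoperimetric inequality for functions invariant under $\GL_m(\F_2)$ bounds this fraction from below. It shows that a loss much larger than $N^{-1/2}$ per bit would grow until it contradicted the fact that the codes achieve capacity.
\end{abstract}

\section{Introduction}

Polar codes~\cite{Ari} and Reed--Muller (RM) codes are spanned by rows of the same matrix, a Kronecker power of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Guruswami and Xia~\cite{GX} showed that the polar choice of rows gets within $\eps$ of capacity at a block length polynomial in $1/\eps$. In this work we show that the Reed--Muller choice, which ignores the channel and keeps the heaviest rows, needs only length $(1/\eps)^{2+o(1)}$. No code has a smaller exponent.

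The result has two limits. It concerns maximum likelihood decoding, and we give no efficient decoder for channels that make errors. It also excludes the BSC itself, because our argument needs room to make the channel harder, and the BSC is the hardest channel of its capacity.

\subsection{Context}

Let $W$ be a binary-input memoryless symmetric (BMS) channel of capacity $I(W)$. Reliable communication at rate $I(W)-\eps$ requires block length $\Omega(1/\eps^2)$, and random codes attain this~\cite{Str}. A family that needs length about $(1/\eps)^\mu$ is said to have \emph{scaling exponent} $\mu$. Polar codes have a finite exponent~\cite{GX,HAU}, but the standard analysis of their decoder cannot give less than $3.579$~\cite{HAU}. Large kernels, searched for separately for each channel, bring it down to any constant above $2$~\cite{GRY}.

The code $\RM(r,m)$ consists of the evaluations on $\F_2^m$ of the polynomials of degree at most $r$, and has length $N=2^m$. These codes achieve capacity. This was proved for erasures in~\cite{KKMPSU}, and for all BMS channels by Reeves and Pfister~\cite{RP} (bit error) and Abbe and Sandon~\cite{AS} (block error). How fast they do so has been asked repeatedly~\cite{MHU,HKOPU,AY,ASY,BLRS}. The erasure proof locates the threshold to within about $1/\log N$. The proofs for general channels compare RM codes of neighboring lengths, whose rates already differ by $\Theta(1/\sqrt{\log N})$. Neither approach gives a finite scaling exponent.

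\subsection{Our result: Reed--Muller codes have scaling exponent two}

Every BMS channel is a mixture of BSCs. The receiver learns a random \emph{reliability} $t\in[0,1]$ and sees the input flipped with probability $(1-t)/2$. We call $\Var(t^2)$ the \emph{spread} of the channel. It is positive unless the channel is a BSC. Rates and entropies are in nats.

\begin{theorem}\label{thm:main}
For all $\kappa>0$ and $\delta\in(0,1/4)$ there is an $m_0$ with the following property. Let $W$ be a BMS channel of spread at least $\kappa$, let $m\ge m_0$ and $N=2^m$, and let $R$ be the rate of $\RM(r,m)$.
\begin{enumerate}
\item[(a)] If $R\le I(W)-N^{-1/2+\delta}$, then maximum likelihood decoding of $\RM(r,m)$ on $W$ has block error probability at most $\exp(-N^{\delta/2})$.
\item[(b)] For every $r$, a uniform codeword $X$ and its channel output $Y$ satisfy
\[ I(X;Y)\ge N\min\{R,I(W)\}-N^{1/2+\delta}.\]
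\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The rates of RM codes are spaced about $m^{-1/2}$ apart, so the uniformity in $W$ matters. For example, on the Gaussian channel the theorem puts the noise threshold of the RM code of dimension $N/2$ within $N^{-1/2+o(1)}$ of the Shannon limit.
\item Let $W$ be any BMS channel with $0<I(W)<\ln2$, such as a BSC, and fix a small $\eta>0$. Choose $r$ with $R/I(W)\in[1-\eta,1-\eta/2]$. Puncture each coordinate with probability $\pi$, where $(1-\pi)I(W)=R+N^{-1/2+\delta}$. The channel $W$ followed by these erasures has spread at least $\pi(1-\pi)(\E t^2)^2$, so the theorem applies. Most of the punctured codes therefore have rate $I(W)-O(N^{-1/2+\delta})$ and vanishing block error probability on $W$.
\end{enumerate}

\subsection{Techniques}

Let $M\in[-1,1]$ be the posterior mean of one code bit given the outputs at all other positions. As the capacity rises past the rate, $\E M^2$ climbs from $0$ to $1$ over a window of some width $\ell$. By the area theorem, the gap to capacity is about $\ell$.

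We vary the channel in a second direction as well, moving it towards the BSC at fixed capacity. If $M$ only took the values $0$ and $\pm1$, this would not change $H(X\mid Y)$. In general $H(X\mid Y)/N$ grows at a rate of order $B=\E[M^2(1-M^2)]$. So if $B\ge d\ell$ inside the window, then $\ln\ell$ grows at a rate of order $d$. The window remains short even for the BSC. If $d$ is large enough compared with $\ln(1/\ell)$, the window must have been tiny at the start.

The lower bound on $B$ is isoperimetric. The function $M$ has total influence about $1/\ell$, so the event that the bit is known has surface area at most about $\sqrt{B/\ell}$. Its normal vector lives on the coordinates that are themselves half known. Unless $\ell\le N^{-1/2+o(1)}$, these form a sparse set. We prove that a $\GL_m(\F_2)$-invariant event with sparse normal vectors has large surface area (Section~\ref{sec:iso}).

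One case escapes this argument: a long thin tail of the window on the side where the rate exceeds capacity. There $M$ may be small everywhere. We treat this case by a direct Fourier estimate in Section~\ref{sec:tail}.

\subsection{Related work}

Hassani, Kudekar, Ordentlich, Polyanskiy and Urbanke~\cite{HKOPU} proved that, on the erasure channel and the BSC, the block error probability of RM codes has a transition of width $N^{-1/2+o(1)}$. As they stress, this does not locate the transition. Our problem is its location. An account of the nesting method for general channels is in~\cite{PR}.

Several of our tools are borrowed. Differentiating entropy along a family of channels is the method of~\cite{MMRU}, and the power series in $M$ is used as in~\cite{RP}. The extremality of the BSC comes from information combining~\cite{LHHH,SSZ}. That small influences force a large boundary is a theme of Talagrand~\cite{Tal} and Eldan and Gross~\cite{EG}. We reach it through noise sensitivity~\cite{BKS}, as in~\cite{Led,EKLM}. The use of higher derivatives under a large symmetry group follows Bourgain and Kalai~\cite{BK}. Lemma~\ref{l:four} is a Gaussian variant of a fourth moment estimate of Abbe and Sandon~\cite{AS}. The count of light codewords follows~\cite{KLP}, and its use for block error follows~\cite{KKMPU}.

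\section{Preliminaries}

We identify a BMS channel with the law $\nu$ of its reliability. The input is $X\in\{\pm1\}$ and the output is $Y=XZ$, where $Z=\pm t$ with probability $(1\pm t)/2$. The capacity is $I(\nu)=\E_\nu J(t)$, where
\[ J(t)=\tfrac12\big[(1+t)\ln(1+t)+(1-t)\ln(1-t)\big]=\sum_{n\ge1}w_nt^{2n},\qquad w_n=\frac1{2n(2n-1)}.\]
If $\E X=a$, then $I(X;Y)=\E_\nu[J(t)-J(at)]$. For $0\le a<1$ we can write
\begin{equation}\label{eq:rho}
J(at)=a^2J(t)-a^2(1-a^2)\rho(a,t),\qquad \rho(a,t)=\sum_{n\ge2}w_nt^{2n}(1+a^2+\dots+a^{2n-4}).
\end{equation}
The function $\rho$ is uniformly continuous when $t$ stays away from $1$. Put $\rho_\nu(a)=\E_\nu\rho(a,t)$.

\begin{lemma}\label{l:bsc}
If $I(\nu)=J(t_0)$, then $\rho_\nu(a)\ge\rho(a,t_0)$ for $0<a<1$. If $\nu$ has spread at least $\kappa>0$, the difference is at least some $c(\kappa)>0$.
\end{lemma}
\begin{proof}
Let $\Delta_n=t_0^{2n}-\E t^{2n}$. The norms $\|t\|_{2n}$ increase, so $\Delta_n$ changes sign at most once, from $+$ to $-$. As $\sum w_n\Delta_n=0$, all partial sums $S_n$ of this series are nonnegative. Summation by parts gives
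\[ J(at_0)-\E J(at)=(1-a^2)\sum_nS_na^{2n}\ge\tfrac12\Delta_1a^2(1-a^2).\]
Since $J(\sqrt u)-u^2/12$ is convex, $J(t_0)-J(\sqrt{\E t^2})\ge\Var(t^2)/12$. This bounds $\Delta_1$ from below.
\end{proof}

We also need three facts about functions of a standard Gaussian vector $g$. Let $\hat u(\alpha)$ be the coefficients of $u$ in the orthonormal Hermite basis. Let $u^{=j}$, $u^{\le d}$ and $u^{>d}$ be its parts of the indicated degrees. Hypercontractivity~\cite{OD} says that for $q\ge2$,
\begin{equation}\label{eq:hyper}
\|u^{\le d}\|_q\le(q-1)^{d/2}\|u\|_2,\qquad \|u^{\le d}\|_2\le(q-1)^{d/2}\|u\|_{q/(q-1)}.
\end{equation}
Let $P$ be the Ornstein--Uhlenbeck operator at time $1/d$, which multiplies $\hat u(\alpha)$ by $e^{-|\alpha|/d}$. Thus $Pu(g)=\E u_g$, where $u_g(g')=u(e^{-1/d}g+\sqrt{1-e^{-2/d}}\,g')$. Write $|\cdot|$ for the Euclidean norm of a tensor. Gaussian integration by parts gives
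\begin{equation}\label{eq:grad}
|\nabla^jPu(g)|^2=j!\,(e^{2/d}-1)^{-j}\,\|u_g^{=j}\|_2^2\le(jd)^j\,\|u_g^{=j}\|_2^2 .
\end{equation}
Finally, if $0\le f\le1$, then the semigroup at time $s$ satisfies $|\nabla P_sf|\le(2s)^{-1/2}$. Inserting this in $\E[f(f-Pf)]=\int_0^{1/d}\E\langle\nabla f,\nabla P_sf\rangle\,ds$, as in~\cite{Led}, gives
\begin{equation}\label{eq:ledoux}
\|f^{>d}\|_2^2\le3d^{-1/2}\,\E|\nabla f|.
\end{equation}

\section{Reed--Muller codes}\label{sec:rm}

\subsection{Standing assumptions and known facts}

Until the final proof we fix a sequence of codes $\RM(r,m)$ and of channels $W$ of spread at least $\kappa$. We assume that $m\to\infty$ and that $R$ and $I(W)$ tend to a common limit $I_0\in(0,\ln2)$. Hence $r=m/2+O(\sqrt m)$. The letter $C$ and the symbols $\lesssim$ and $\asymp$ stand for constants that depend only on $I_0,\kappa,\delta$. We always take $m$ large.

We write codewords as $\pm1$ vectors indexed by $\F_2^m$. The code is invariant under the affine group, which is doubly transitive. Its distance is $2^{m-r}$ and its dual is $\RM(m-r-1,m)$.

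\begin{fact}[{\cite[Theorem 1]{AS}}]\label{f:as}
On a fixed BMS channel, RM codes whose rates have limit superior below capacity have block error probability $2^{-2^{\Omega(\sqrt m)}}$.
\end{fact}

\begin{lemma}\label{l:klp}
Let $\beta=2^{-m^{0.51}}$ and fix $z\in(0,1)$. In the code and in its dual, the sum of $z^{\mathrm{wt}(c)}$ over the codewords with $0<\mathrm{wt}(c)\le2\beta N$ is at most $\exp(-N^{1/3})$.
\end{lemma}

A proof is included in Appendix~\ref{app:weights}.

\subsection{Extrinsic means}

Send a uniform codeword $X$ through $\nu$, so that $Y_i=X_iZ_i$. Put
\[ F(\nu)=H(X\mid Y)/N,\qquad D(\nu)=F(\nu)-R+I(\nu),\qquad L(\nu)=\min\{F(\nu),D(\nu)\}.\]
Here $ND(\nu)$ is the divergence of $Y$ from the product of its marginals. The \emph{loss} $L$ equals $\min\{R,I(\nu)\}-I(X;Y)/N$.

Let $M_i(Y)=\E[X_i\mid Y_{-i}]$, where $Y_{-i}$ omits coordinate $i$, and let $M=M_0$. The entropy is linear in the channel at each coordinate, and $H(X\mid Y)=H(X\mid Y_{-i})-I(X_i;Y_i\mid Y_{-i})$. So along a segment $\nu+s\xi$ of channels,
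\begin{equation}\label{eq:interp}
\frac{d}{ds}D(\nu+s\xi)=\E\int J(Mt)\,\xi(dt).
\end{equation}
In particular, $D(\nu)\le D(\nu')$ whenever $\E_\nu J(at)\le\E_{\nu'}J(at)$ for all $a$.

For a codeword $c$ we have $M_i(cz)=c_iM_i(z)$, where $cz$ is the coordinatewise product. Hence $M(Z)=X_0M(Y)$. Given $|M|>0$, the variable $M(Z)$ is negative with probability $(1-|M|)/2$.

Given the outputs outside $\{i,j\}$, let $a,b$ be the means of $X_j,X_i$ and let $s_{ij}$ be their covariance. Bayes' rule gives
\begin{equation}\label{eq:pair}
M_j=a+\frac{s_{ij}Y_i}{1+bY_i}.
\end{equation}
Write $s_i=s_{i0}$. Call the coordinate $i$ \emph{$\eps$-crisp} if $M_i$ is within $\eps^2$ of $\{-1,0,1\}$. We will track
\[ V=\E M^2,\qquad B=\E[M^2(1-M^2)],\qquad K=\sum_{i\ne0}\E s_i^2,\qquad K_\eps=\sum_{i\ne0}\E\big[s_i^2\,\one(i\text{ is $\eps$-crisp})\big].\]
These are unchanged if $Y$ is replaced by $Z$. By double transitivity $\E s_{ij}^2=K/(N-1)$.

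\subsection{A two-parameter family of channels}

Let $J(t_0)=I_0$ and fix $t_*\in(t_0,1)$. We choose four laws with smooth densities on $[0,t_*]$ that are constant near $0$.
\begin{itemize}
\item $\omega_0$ has capacity $I_0$ and a strictly positive density.
\item $\omega_1$ has capacity $I_0$ and is so concentrated near $t_0$ that $\inf_a(\rho_{\omega_0}(a)-\rho_{\omega_1}(a))>0$. This is possible by Lemma~\ref{l:bsc}.
\item $\omega_-$ is supported very near $0$, and $\omega_+$ is supported slightly above $t_0$.
\end{itemize}
For a small constant $\zeta>0$ and $\theta,\lambda\in[0,1]$, set
\[ \nu_{\theta,p}=(1-2\zeta)\big[(1-\lambda)\omega_-+\lambda\omega_+\big]+\zeta\big[(2-\theta)\omega_0+\theta\omega_1\big].\]
Here $p$ denotes the capacity of the right side. It is an affine function of $\lambda$ with range $[p_-,p_+]$, where $p_-<I_0<p_+$. We write $F(\theta,p)$ for $F(\nu_{\theta,p})$, and so on.

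In this family the noise has a smooth density on $[-t_*,t_*]$, bounded above and below. So $Z_i=\phi(g_i)$ for independent standard Gaussians $g_i$, with $|\phi'|,|\phi''|\lesssim1$. By \eqref{eq:pair}, the first two derivatives of $M(Z)$ in $g_i$ are $O(|s_i|)$.

\begin{lemma}\label{l:family}
The family can be chosen, independently of $m$, so that $F(W)\le F(0,I(W))$ and so that $F(\theta,p_+),D(\theta,p_-)\le N^{-10}$ for all $\theta$. Also $F(1,p)\to0$ for each fixed $p>I_0$.
\end{lemma}
\begin{proof}
As $\zeta\to0$ and $\omega_-,\omega_+$ concentrate, $\nu_{0,I_0}$ tends to the point mass at $t_0$ and $\nu_{\theta,p_-}$ tends to the point mass at $0$. So we can arrange that $\rho_{\nu_{0,I_0}}\le\rho(\cdot,t_0)+c(\kappa)/2$, and that $\E t^2\le\pi:=I_0/(2\ln2)$ under $\nu_{\theta,p_-}$. For large $m$, Lemma~\ref{l:bsc} gives $\rho_W\ge\rho_{\nu_{0,I(W)}}$. The first claim now follows from \eqref{eq:rho} and \eqref{eq:interp}.

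In the same way $F(\theta,p)$ is at most its value on the BSC of capacity $p$. Fact~\ref{f:as} and Fano's inequality give the claims for $p>I_0$.

Since $J(at)\le t^2J(a)$, the number $D(\theta,p_-)$ is at most its value on the erasure channel that reveals each bit with probability $\pi$. There $ND$ is $\ln2$ times the expected dimension of the dual codewords supported on the revealed set. This is the conditional entropy of the dual code at erasure probability $\pi$. The dual rate tends to $\ln2-I_0<(1-\pi)\ln2$, so Fact~\ref{f:as} applies again.
\end{proof}

\subsection{Bounds on the derivatives}

Let $\nu^\lambda$ be $\nu$ with the reliability multiplied by $\lambda$. It is obtained by flipping each output with probability $(1-\lambda)/2$.

\begin{lemma}\label{l:der}
Throughout the family the following hold.
\begin{enumerate}
\item[(i)] $\partial_\theta L\gtrsim B$, \ $\partial_pD\asymp V$, \ and $-\partial_pF\asymp1-V$.
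\item[(ii)] $K\lesssim\partial_pV$.
\item[(iii)] For small $\eps$ and $p_1<p_2$, \ $\int_{p_1}^{p_2}K_\eps\,dp\lesssim\min\{\eps V(p_2)+B(p_2),\ \eps(1-V(p_1))\}$.
\item[(iv)] For small $\tau$, \ $V(\nu_{\theta,p}^{1-\tau})\ge V(\theta,p-C\tau)$ and $D(\nu_{\theta,p}^{1-\tau})\ge D(\theta,p-C\tau)$, provided $p-C\tau\ge p_-$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\partial_\theta L=\partial_\theta D$, so the first bound follows from \eqref{eq:rho}, \eqref{eq:interp} and the choice of $\omega_1$. Next, $\partial_pD=\sum_n\gamma_n\E M^{2n}$, where $\gamma_n$ is proportional to $w_n\int t^{2n}d(\omega_+-\omega_-)$. These coefficients are positive, sum to $1$, and decay geometrically. Since $-\partial_pF=1-\partial_pD$, both estimates follow.

(ii) Let $\psi$ be convex. Fix $i$ and the outputs outside $\{0,i\}$, and let $M(z)$ be the function \eqref{eq:pair} of $Y_i=z$. If coordinate $i$ has reliability $t$, the mean of $\psi(M)$ is $\Psi(t)=\frac12[\Gamma(t)+\Gamma(-t)]$, where
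\[ \Gamma(z)=(1+bz)\psi(M(z)),\qquad \Gamma''(z)=\psi''(M(z))\,s_i^2\,(1+bz)^{-3}.\]
So $\Psi'(t)=\frac12\int_{-t}^t\Gamma''\ge0$. The support of $\omega_+$ lies a positive distance to the right of that of $\omega_-$. Summing over $i$ therefore gives
\begin{equation}\label{eq:convex}
\partial_p\E\psi(M)\gtrsim\sum_{i\ne0}\E\Big[s_i^2\inf_{|z|\le t_*}\psi''(M(z))\Big].
\end{equation}
Now take $\psi(a)=a^2$. For later use we note that in this case
\begin{equation}\label{eq:square}
\Psi(t)=a^2+s_i^2t^2/(1-b^2t^2).
\end{equation}

(iii) Translating by $i$ shows that $K_\eps=\sum_i\E[s_i^2\one(0\text{ is $\eps$-crisp})]$. If $|s_i|\ge\eps$, then $0$ is $\eps$-crisp with conditional probability $O(\eps)$, because $Y_i$ has bounded density and $|M'(z)|\ge|s_i|/4$. These terms contribute $O(\eps K)$, which (ii) handles. If $|s_i|<\eps$ and $0$ is $\eps$-crisp, then $M(z)$ is within $C\eps$ of $\{-1,0,1\}$ for every $z$. Let $\psi''$ be the indicator of this neighborhood, with $\psi(0)=\psi'(0)=0$. By \eqref{eq:convex} the remaining terms are $O(\partial_p\E\psi(M))$. Finally,
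\[ 0\le\psi(a)\lesssim\eps a^2+a^2(1-a^2),\qquad 0\le\psi(1)-\psi(a)\lesssim\eps(1-a^2).\]

(iv) Consider $\nu_{\theta,p}^\lambda$ for $\lambda\in[1/2,1]$. The arguments above, with \eqref{eq:square} and \eqref{eq:interp}, give $\partial_\lambda V\lesssim K\lesssim\partial_pV$ and $\partial_\lambda D\lesssim V\lesssim\partial_pD$. So $V$ and $D$ increase along the segment from $(p-C\tau,1)$ to $(p,1-\tau)$.
\end{proof}

By (i), $L$ increases with $\theta$, is Lipschitz in $p$, and is largest at $p=R$. The next lemma says that the average in \eqref{eq:interp}, taken over coordinates, is rarely large. It is proved in Appendix~\ref{app:conc}.

\begin{lemma}\label{l:conc}
Let $\xi$ be $\partial_\theta\nu$ or $\partial_p\nu$, and let $Q=\frac1N\sum_i\int J(M_it)\,\xi(dt)$. Suppose that $\alpha\ge N^{-1/8}$, that $\nu$ and $\nu+\alpha\xi$ are in the family, and that $D(\nu+\alpha\xi)-D(\nu)\lesssim\alpha^2$. Then on the channel $\nu$,
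\[ \Pr[Q>C\alpha]\lesssim\alpha^{-4}\,(K/N+N^{-2}).\]
\end{lemma}

Note that $Q\gtrsim\frac1N\sum M_i^2(1-M_i^2)$ for the first choice of $\xi$, and $Q\gtrsim\frac1N\sum M_i^2$ for the second.

\section{An isoperimetric inequality}\label{sec:iso}

For a large parameter $x\le m$, define a degree $d=d(x)$ and a rank $k$ by
\[ (d,k)=\begin{cases}\big(\min\{x^{1.1},m/4\},\ \lceil x^{0.2}\rceil\big)&\text{if }x\le m/\ln m,\\[2pt] \big(x\sqrt{\ln m},\ \lceil(\ln m)^{3/4}\rceil\big)&\text{otherwise.}\end{cases}\]
As $x\to\infty$, both $d$ and $k$ tend to infinity, and
\begin{equation}\label{eq:dk}
d\le x^{1.1},\qquad k\le2x^{0.2},\qquad d=o(kx),\qquad \min\{d,2^kd^{0.8}\}\le m/4.
\end{equation}
The group $\GL=\GL_m(\F_2)$ permutes the coordinates of the Gaussian vector $g=(g_i)_{i\in\F_2^m}$.

\begin{proposition}\label{p:iso}
Fix $c_0>0$ and let $x\le m$ be large enough. Let $f(g)\in[0,1]$ be $\GL$-invariant, independent of $g_0$, and smooth with bounded first and second derivatives. Put $v=\Var f$. Let $U(g)\subseteq\F_2^m$ be $\GL$-equivariant, with $|U(g)|\le e^{-c_0x}N$ for all $g$. If
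\[ v\ge e^{-3x},\qquad \E|\nabla f|^2\le e^{3x},\qquad \E\big|(\partial_if)_{i\notin U}\big|\le e^{-x^{1/4}}v,\]
then $\E|\nabla f|+\E|(\partial_i^2f)_i|\ge\sqrt d\,v/10$.
\end{proposition}

We first need two lemmas. For $i\ne0$, let $\mathcal H_i$ be the span of the Hermite polynomials whose multi-index $\alpha$ has $\alpha_0=0$, $\alpha_i\le d^{0.8}$ and $|\alpha|\le m/4$, and for which $\supp\alpha\cup\{i\}$ has rank at most $k$ over $\F_2$.

\begin{lemma}\label{l:four}
If $u\in\mathcal H_i$ is invariant under the stabilizer of $i$ in $\GL$, then $\|u\|_4\le e^{o(x)}\|u\|_2$.
\end{lemma}
\begin{proof}
Split $u$ according to $\alpha_i$ and according to the rank $j$ of the image of $\supp\alpha$ in $\F_2^m/\langle i\rangle$. By \eqref{eq:hyper} in the variable $g_i$, at the cost of a factor $ke^{O(d^{0.8})}=e^{o(x)}$ we may assume that $\alpha_i=0$ and that $j$ is fixed. Write $u=\sum_Eu_E$, where $u_E$ collects the terms whose support spans the $j$-dimensional subspace $E$ of the quotient. The $u_E$ are orthogonal and have a common norm $\sigma$. So $\|u\|_2^2\ge2^{-O(k^2)}N^j\sigma^2$.

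Suppose that $\E[u_{E_1}u_{E_2}u_{E_3}u_{E_4}]\ne0$. Then one term can be chosen from each factor so that no variable occurs in exactly one of them. Hence $E_1+\dots+E_4$ has a basis in which every vector lies in at least two of the four spaces. Each space contains at most $j$ basis vectors, so the sum has dimension $n\le2j$. There are at most $2^{O(k^2)}N^n$ quadruples with a given $n$.

If $n<2j$, we bound the expectation by $9^{m/4}\sigma^4\le N\sigma^4$ using \eqref{eq:hyper}. If $n=2j$, then each basis vector lies in exactly two of the spaces and each space is spanned by basis vectors. So any three of the spaces meet trivially, and each variable occurs in at most two of the four factors. Repeated use of Cauchy--Schwarz then bounds the expectation by $\sigma^4$. In total $\E u^4\le2^{O(k^2)}N^{2j}\sigma^4$, and $k^2=o(x)$.
\end{proof}

\begin{lemma}\label{l:sparse}
Assume the hypotheses of Proposition~\ref{p:iso}, and assume $\E|\nabla f|\le\sqrt d\,v$. Let $\eta=e^{-c_0x}$. There is an equivariant set $\tilde U(g)$ of size at most $\sqrt\eta N$ with the following property. For $1\le j\le k$, the entries of $\nabla^jPf$ that have some index outside $\tilde U$ have expected sum of squares $o(v)$.
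\end{lemma}
\begin{proof}
Let $q=x/(x-1)$, $w=|\nabla f|$ and $w'=|(\partial_if)_{i\notin U}|$. From $\|\cdot\|_q\le\|\cdot\|_1^{1-2/x}\|\cdot\|_2^{2/x}$ and the hypotheses we get $\|w\|_q=O(\sqrt d\,v)$ and $\|w'\|_q=O(e^{-x^{1/4}}v)$. Define
\[ \tilde U=\{i:\ P(w^q\one_{i\in U})>\sqrt\eta\,P(w^q)\}.\]
Summing over $i$ shows that $|\tilde U|\le\sqrt\eta N$.

Let $\mathcal E(g)$ be the Euclidean norm of the entries in question. Use the symmetry of the tensor and $\partial_iP=e^{-1/d}P\partial_i$, and apply \eqref{eq:grad} and \eqref{eq:hyper} to $\partial_if$. This gives
\[ \mathcal E^2\le(kdx)^k\sum_{i\notin\tilde U}\big(P|\partial_if|^q\big)^{2/q}.\]
Split $\partial_if$ according to whether $i\in U$. By Minkowski's inequality,
\[ \sum_i\big(P(|\partial_if|^q\one_{i\notin U})\big)^{2/q}\le\big(P(w'^q)\big)^{2/q}.\]
For the other part put $n_i=\partial_if/w$. If $i\notin\tilde U$, H\"older's inequality gives
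\[ P(|\partial_if|^q\one_{i\in U})\le\big(P(w^qn_i^2)\big)^{q/2}\big(\sqrt\eta\,P(w^q)\big)^{1-q/2}.\]
Raised to the power $2/q$, these sum to at most $\eta^{1/4}(P(w^q))^{2/q}$. By Jensen's inequality,
\[ \E\mathcal E\le(kdx)^{k/2}\big(\|w'\|_q+\eta^{1/8}\|w\|_q\big).\]
Since $0\le f\le1$, \eqref{eq:grad} also gives $\mathcal E\le(kd)^{k/2}$ pointwise. So $\E\mathcal E^2\le e^{O(k\ln x)-x^{1/4}}v=o(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:iso}]
Suppose the conclusion fails. We divide $v=\sum_{\alpha\ne0}\hat f(\alpha)^2$ into four parts.

\emph{Large degree.} By \eqref{eq:ledoux}, the $\alpha$ with $|\alpha|>d$ contribute at most $0.3v$. From now on $|\alpha|\le d$.

\emph{Large degree in one variable.} By \eqref{eq:grad},
\[ \sum_\alpha\sum_i\alpha_i(\alpha_i-1)e^{-|\alpha|/d}\hat f(\alpha)^2=\sum_i\E[\partial_i^2f\cdot\partial_i^2Pf]\le2d\cdot\sqrt d\,v.\]
So the $\alpha$ with some $\alpha_i>d^{0.8}$ contribute $O(d^{-0.1}v)$.

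\emph{Support of rank at least $k$.} Let $\Gamma=\nabla^kPf$, and let $T$ range over the linearly independent $k$-tuples. Each support of this kind contains some $T$. So the contribution is at most $e^2\sum_T\|\Gamma_T^{\le d}\|_2^2$. By Lemma~\ref{l:sparse}, up to a factor $2$ and an additive $o(v)$ we may replace $\Gamma_T$ by $\Gamma_T\one(T\subseteq\tilde U)$. The group acts transitively on the tuples, of which there are at least $N^k/4$. So $\Pr[T\subseteq\tilde U]\le4\eta^{k/2}$. By \eqref{eq:hyper} and H\"older's inequality,
\[ \sum_T\big\|(\Gamma_T\one(T\subseteq\tilde U))^{\le d}\big\|_2^2\le3^d\cdot2\eta^{k/4}\sum_T\|\Gamma_T\|_2^2\le3^d\cdot2\eta^{k/4}(kd)^kv.\]
The last step is \eqref{eq:grad} for $f-\E f$. The bound is $o(v)$, because $d=o(kx)$.

\emph{The rest.} The remaining $\alpha$ have fewer than $2^k$ points in their support, so $|\alpha|\le m/4$ by \eqref{eq:dk}. Let $\Pi_i$ project onto $\mathcal H_i$. The contribution is at most $e^2\sum_{i\ne0}\|\Pi_i\partial_iPf\|_2^2$. As before we may replace $\partial_iPf$ by $u_i=\partial_iPf\cdot\one(i\in\tilde U)$, which is invariant under the stabilizer of $i$. Since $\|\Pi_iu_i\|_2^2\le\|u_i\|_{4/3}\|\Pi_iu_i\|_4$, Lemma~\ref{l:four} gives
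\[ \sum_i\|\Pi_iu_i\|_2^2\le e^{o(x)}\sum_i\|u_i\|_{4/3}^2\le e^{o(x)}\eta^{1/4}\,\E|\nabla Pf|^2\le e^{o(x)}\eta^{1/4}dv=o(v).\]

Altogether $v\le0.3v+o(v)$, a contradiction.
\end{proof}

\section{Speed of transition}

Our goal in this section is the following bound on the loss.

\begin{proposition}\label{p:loss}
For each fixed $\delta\in(0,1/4)$ and large $m$, we have $L(0,p)\le N^{-1/2+\delta}$ for all $p$.
\end{proposition}

We track $A(\theta)=\int_{p_-}^{p_+}L(\theta,p)\,dp$, which plays the role of the squared width of the transition. By Lemma~\ref{l:der}(i), $L\lesssim\sqrt A$ and $A'\gtrsim\int B\,dp$. The main step shows that $A$ grows very fast unless it is close to $1/N$.

\begin{proposition}\label{p:growth}
Let $x$ be large enough, put $\alpha=e^{-\delta x/8}$, and suppose that $\theta+\alpha\le1$ and
\[ \max\{e^{-2x},N^{-1+\delta}\}\le A(\theta)\le A(\theta+\alpha)\le e^{-x}.\]
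Then $A'(\theta)\gtrsim d(x)A(\theta)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:loss}]
By Lemma~\ref{l:family} and Lipschitz continuity, $A(1)\le e^{-x_0}$ for some $x_0\to\infty$. Put $x_j=2^jx_0$, $\theta_0=1$ and
\[ \theta_{j+1}=\theta_j-e^{-\delta x_j/8}-Cx_j/d(x_j).\]
The steps with $x_j\le m$ have total length $O(x_0^{-0.1}+\ln\ln m/\sqrt{\ln m})=o(1)$. So all these $\theta_j$ are positive.

Suppose that $N^{-1+\delta}<A(\theta_j)\le e^{-x_j}$. We claim that $A(\theta_{j+1})\le\max\{e^{-2x_j},N^{-1+\delta}\}$. If not, Proposition~\ref{p:growth} applies on an interval of length $Cx_j/d(x_j)$ starting at $\theta_{j+1}$. For large $C$, the function $\ln A$ rises by at least $x_j$ on this interval, which contradicts $A(\theta_j)\le e^{-x_j}$. By induction $A(0)\le N^{-1+\delta}$, and so $L(0,p)\lesssim N^{-1/2+\delta/2}$.
\end{proof}

The rest of the section proves Proposition~\ref{p:growth}. We fix $\theta$ and $x$, write $A=A(\theta)$ and $d=d(x)$, and note that $x\le\ln N\le m$.

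\subsection{Reduction to one band}

Since $V$ increases with $p$, the set where $n\le\ln\frac V{1-V}<n+1$ is an interval, which we call band $n$. Let $\ell_n$ be its length and put $y_n=e^{-|n|}$. On this band $V(1-V)\asymp y_n$, and $V$ varies by $O(y_n)$.

By Lemmas~\ref{l:family} and~\ref{l:der}(i), on a band $n<0$ we have $L\le D\lesssim N^{-10}+\sum_{j\le n}y_j\ell_j$. On a band $n\ge0$ we have $L\le F\lesssim N^{-10}+\sum_{j\ge n}y_j\ell_j$. As $A\ge1/N$, integrating gives
\begin{equation}\label{eq:hardy}
A\lesssim\sum_{n,j}e^{-|n-j|/2}(\sqrt{y_n}\,\ell_n)(\sqrt{y_j}\,\ell_j)\lesssim\sum_ny_n\ell_n^2.
\end{equation}
Conversely, both $F$ and $D$ are $\gtrsim y_n\ell_n$ on the middle third of band $n$. So
\begin{equation}\label{eq:yl}
y_n\ell_n^2\lesssim A\le e^{-x}.
\end{equation}
For a small constant $c_1$, the bands with $\ell_n^2<c_1A$ or $y_n<c_1A$ contribute $O(c_1A)$ to \eqref{eq:hardy} and can be dropped. It is therefore enough to prove that $\int B\,dp\ge c_2\,d\,y\ell^2$ over each remaining band, for some constant $c_2\in(0,1)$. Here $y=y_n$ and $\ell=\ell_n$.

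Suppose that this fails for some remaining band. Put $\eps=\alpha^{1/8}$ and $\tau=\ell/x$. The last quarter of the band has a point $p_2$ with $B(p_2)\lesssim d\,y\ell$. Apply Lemma~\ref{l:der}(ii)--(iv) and Markov's inequality on the middle half of the band. We find a point $p$ there at which
\begin{equation}\label{eq:point}
\begin{gathered}
B\lesssim c_2\,d\,y\ell,\qquad K\lesssim y/\ell,\qquad K_\eps\lesssim(\eps+d\ell\,\one_{n<0})\,y/\ell,\\
V-V(\nu_{\theta,p}^{1-2\tau})\lesssim\tau y/\ell=y/x.
\end{gathered}
\end{equation}
The implied constants do not depend on $c_2$. We work on this channel from now on.

Let $h$ be a smooth increasing function with $h=0$ on $[-1,1/4]$ and $h=1$ on $[3/4,1]$. Put $f=h(M(Z))$, viewed as a function of $g$. It is $\GL$-invariant and independent of $g_0$. Both $\partial_if$ and $\partial_i^2f$ are $O(|s_i|)$. They vanish outside the event $1/4\le M\le3/4$, which has probability $O(B)$. By Cauchy--Schwarz,
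\begin{equation}\label{eq:surface}
\E|\nabla f|+\E|(\partial_i^2f)_i|\lesssim\sqrt{BK}\lesssim\sqrt{c_2d}\;y.
\end{equation}
We derive a contradiction in each of two cases.

\subsection{Short bands and the decodable side}

Suppose that $\ell\le e^{-x^{0.3}}$ or $n\ge0$. We check the hypotheses of Proposition~\ref{p:iso}.

First, $B=o(V)$. For short bands this follows from \eqref{eq:point}. Otherwise $n\ge0$, and $B\le1-V=o(1)$ by \eqref{eq:yl}. Hence
\[ \Pr[f=1]\ge\tfrac12\Pr[|M|\ge3/4]\ge\tfrac12\big(V-\tfrac{16}7B\big)\gtrsim V,\qquad \Pr[f=0]\ge\tfrac12\E(1-|M|)\ge\tfrac14(1-V).\]
So $v=\Var f\gtrsim y\gtrsim e^{-2x}$. Also $\E|\nabla f|^2\lesssim K\lesssim1/\ell\lesssim e^x$.

Next, $D(\theta+\alpha,p)-D(\theta,p)\le L(\theta+\alpha,p)\lesssim e^{-x/2}\le\alpha^2$, and $\alpha\ge N^{-\delta/8}$. So Lemma~\ref{l:conc} applies in the direction of $\theta$. Let $U$ be the set of coordinates that are not $\eps$-crisp if $Q\le C\alpha$, and let $U$ be empty otherwise. Each member of $U$ has $M_i^2(1-M_i^2)\gtrsim\eps^4=\sqrt\alpha$. So $|U|\le\alpha^{1/3}N$, and we take $c_0=\delta/24$. Finally,
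\[ \E\big|(\partial_if)_{i\notin U}\big|\lesssim\sqrt{BK_\eps}+\sqrt{K\Pr[Q>C\alpha]}\lesssim y\sqrt{d\big(\eps+de^{-x^{0.3}}\big)}+\frac y{\alpha^2}\Big(\frac1{\ell\sqrt N}+\frac1{N\sqrt{y\ell}}\Big).\]
As $\ell^2,y\gtrsim N^{-1+\delta}$, the last term is $O(yN^{-\delta/4})$. So the whole expression is at most $e^{-x^{1/4}}v$.

Proposition~\ref{p:iso} now contradicts \eqref{eq:surface} if $c_2$ is small enough.

\subsection{Long bands on the undecodable side}\label{sec:tail}

Suppose that $n<0$ and $\ell>e^{-x^{0.3}}$. For very large $x$ there is no such band, because the dual code has few light words. The following lemma is proved in Appendix~\ref{app:weights}.

\begin{lemma}\label{l:dual}
If $F(\theta,R)\le\exp(-m^{0.52}/3)$, then $D(\theta,R-e^{-m^{0.35}})\le N^{-10}$.
\end{lemma}

If $x>m^{0.52}$, the lemma applies, since $F(\theta,R)\lesssim e^{-x/2}$. On our band $-\partial_pF\gtrsim1$, so the band ends before $R+O(e^{-x/2})$. As $\ell>e^{-m^{0.3}}$, its middle third lies to the left of $R-e^{-m^{0.35}}$. There $D\gtrsim y\ell\gtrsim N^{-2}$, which contradicts the lemma.

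So $x\le m^{0.52}$ and $d=x^{1.1}$. From \eqref{eq:yl} and \eqref{eq:point},
\begin{equation}\label{eq:weak}
e^{-3x}\le V\le e^{-x/2},\qquad K\le1,\qquad\tau\ge e^{-2x^{0.3}}.
\end{equation}
The point $p+e^{-x/4}$ is still in the band. So Lemma~\ref{l:conc} applies in the direction of $p$ with step $e^{-x/4}$, and gives
\begin{equation}\label{eq:q}
\Pr\Big[\frac1N\sum_iM_i^2>Ce^{-x/4}\Big]\le N^{-0.9}.
\end{equation}

View $M=M(Z)$ as a function of $g$. On the one hand $\|M^{>d}\|_2^2\le\E|\nabla M|^2/d\lesssim K/d$. On the other hand $\|M-f\|_2^2\lesssim B$, where for negative values we use $\E[M^2\one(M<0)]=\frac12\E[M^2(1-|M|)]$. With \eqref{eq:ledoux} and \eqref{eq:surface} this gives $\|M^{>d}\|_2^2\lesssim B+\sqrt{BK/d}$. The smaller of the two bounds is $O(\sqrt{BK/d})=O(\sqrt{c_2}\,V)$. For small $c_2$ we get $\|M^{\le d}\|_2^2\ge V/2$. The next lemma contradicts this, and so completes the proof of Proposition~\ref{p:growth}.

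\begin{lemma}\label{l:weak}
In the present case $\|M^{\le d}\|_2^2=o(V)$.
\end{lemma}

The proof uses the fact that a few code bits are nearly independent given the output. Write $X_S=\prod_{i\in S}X_i$. The following lemma is proved in Appendix~\ref{app:indep}.

\begin{lemma}\label{l:indep}
For each set $S$ of $n$ coordinates there is a function $\Delta_S\in[0,1]$ of the outputs outside $S$, with $\E\Delta_S^2\le n^2K/(N-1)$, such that for $i\in S$ and $S'\subseteq S\setminus\{i\}$,
\[ \Big|\E[X_S\mid Y_{-S}]-\prod_{j\in S}M_j(Y)\Big|\le C^n\Delta_S,\qquad\big|\E[(X_i-M_i(Y))X_{S'}\mid Y_{-i}]\big|\le C^n\Delta_S.\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:weak}]
Let $G$ be a polynomial of degree at most $d$ in $(g_i)_{i\ne0}$ with $\|G\|_2=1$. We show that $\E[M(Z)G]=o(\sqrt V)$. In this proof put $k=\lceil\sqrt x\rceil$. Then $kd=O(m^{0.84})$, so factors $e^{O(kd)}$ are $N^{o(1)}$.

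\emph{Smoothing.} Let $\tilde M(z)=\E_\sigma M((1-2\tau)\sigma z)$, where the $\sigma_i$ are independent signs of mean $1-2\tau$. The variable $M((1-2\tau)\sigma Y)$ is the extrinsic mean for the degraded channel $\nu_{\theta,p}^{1-2\tau}$. So $\|M-\tilde M\|_2^2\le V-V(\nu_{\theta,p}^{1-2\tau})=o(V)$, and it suffices to bound $\E[\tilde M(Z)G]$.

For fixed reliabilities $t=(|z_i|)_i$, the function $\tilde M$ is multilinear in the signs of the $z_i$. Let $\partial_T\tilde M$ be its derivative in the signs indexed by $T$. Then $\partial_T\tilde M(Z)=X_0X_T\,\partial_T\tilde M(Y)$. Each $\sigma_i$ has variance at least $\tau$, so Parseval's identity in $\sigma$ gives
\begin{equation}\label{eq:parseval}
\sum_T\tau^{|T|}\|\partial_T\tilde M\|_2^2\le V.
\end{equation}

\emph{Expansion in the signs.} Let $\chi_i=(\operatorname{sgn}Z_i-t_i)/\sqrt{1-t_i^2}$ and $\chi_S=\prod_{i\in S}\chi_i$. Then $G=\sum_{|S|\le d}G_S(t)\chi_S$, where $G_S=\E[G\chi_S\mid t]$. Only the Hermite terms of $G$ whose support contains $S$ affect $G_S$. Let $n_S$ be the norm of the sum of these terms. Using \eqref{eq:hyper} for the first bound, we have
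\begin{equation}\label{eq:GS}
\|G_S\|_8\le C^dn_S,\qquad\sum_Sn_S^2\le2^d,\qquad\sum_in_{S\cup\{i\}}^2\le d\,n_S^2.
\end{equation}
For any $T\subseteq S$, with $b_T=\prod_{i\in T}\sqrt{1-t_i^2}$, averaging over the signs in $T$ gives
\begin{equation}\label{eq:parts}
\E[\tilde M(Z)G_S\chi_S]=\E\big[X_0X_T\,\partial_T\tilde M(Y)\,b_TG_S\,\chi_{S\setminus T}\big].
\end{equation}

\emph{Sets $S$ of rank at least $k$.} Take $T=S$ in \eqref{eq:parts}. We may then replace $X_0X_S$ by its mean $\mu_S$ given the outputs outside $S\cup\{0\}$. Let $S'\subseteq S$ be an independent $k$-tuple. Transitivity on such tuples gives $\E\prod_{i\in S'}M_i^2\le4\,\E(\frac1N\sum M_i^2)^k$. By Lemma~\ref{l:indep} and \eqref{eq:q},
\[ \|\mu_S\|_4^4\le\E\mu_S^2\lesssim(Ce^{-x/4})^k+N^{-0.9},\qquad\text{so}\qquad\|\mu_S\|_4\le e^{-x^{1.5}/20}.\]
By \eqref{eq:weak}, \eqref{eq:parseval} and \eqref{eq:GS}, these sets contribute at most
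\[ \sum_S\|\mu_S\|_4\|\partial_S\tilde M\|_2\|G_S\|_4\le e^{-x^{1.5}/20}\,\tau^{-d/2}C^d\sqrt V=o(\sqrt V).\]

\emph{Sets $S$ of rank less than $k$.} Choose a basis $T(S)\subseteq S$ and use it in \eqref{eq:parts}. At most $2^{kd}$ sets share a basis. Now replace $X_0$ by $M(Y)$. Given $Y_{-0}$, the factor $X_T\chi_{S\setminus T}$ is a multilinear polynomial in $(X_i)_{i\in S}$ with coefficients at most $C^d$. By Lemma~\ref{l:indep}, the error for $S$ is at most $C^d\|\Delta_{S\cup\{0\}}\|_4\|\partial_T\tilde M\|_2\|G_S\|_4$. These errors sum to $N^{-1/4+o(1)}\sqrt V$. What remains is
\begin{equation}\label{eq:mainterm}
\Big|\sum_T\E[M(Z)\,\partial_T\tilde M(Z)\,b_TR_T]\Big|\le\tau^{-k/2}\sqrt V\,\Big(\sum_T\E[M^2R_T^2]\Big)^{1/2},
\end{equation}
where $R_T=\sum_{S:\,T(S)=T}G_S\chi_{S\setminus T}$.

Expand $R_T^2$ into terms indexed by pairs $S,S'$. Averaging $M^2$ over the at most $2d$ signs in $S\cup S'$ changes it by $O(dN^{-1/2})$ in $L^2$, by \eqref{eq:pair} and $K\le1$. After this averaging the terms with $S\ne S'$ have mean zero. With $w(t)=\E[M^2\mid t]$ we get
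\[ \sum_T\E[M^2R_T^2]\le\sum_S\E[wG_S^2]+N^{-1/2+o(1)}=V+\sum_S\Cov(w,G_S^2)+N^{-1/2+o(1)}.\]
By \eqref{eq:square}, resampling $t_i$ changes $w$ by $O(\E[s_i^2\mid t])$. Since $|s_i|\le1$, this change has $L^{4/3}$ norm $O(N^{-3/4})$. The change in $G_S$ involves only Hermite terms whose support contains $S\cup\{i\}$. So the change in $G_S^2$ has $L^4$ norm at most $C^dn_Sn_{S\cup\{i\}}$. Expand the covariance in martingale differences, and use H\"older's inequality and \eqref{eq:GS}:
\[ \Cov(w,G_S^2)\le C^dN^{-3/4}n_S\sum_in_{S\cup\{i\}}\le C^d\sqrt d\,N^{-1/4}n_S^2.\]
Hence $\sum_T\E[M^2R_T^2]\le2V$. By \eqref{eq:weak}, the right side of \eqref{eq:mainterm} is at most $e^{O(x^{0.8})-x/4}\sqrt V=o(\sqrt V)$.
\end{proof}

\section{From entropy to block error}

Proposition~\ref{p:loss} leaves the decoder with a list of $\exp(N^{1/2+o(1)})$ codewords. A slightly better channel singles out the right one.

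\begin{lemma}\label{l:block}
If $p\ge R+N^{-1/2+\delta}$, then $NF(0,p)\le\exp(-N^{\delta/2})$.
\end{lemma}
\begin{proof}
Let $\eps=N^{-1/2+2\delta/3}$. Besides the output $Y$ of $\nu_{0,R}$, give the receiver an extra look at each bit, independently with probability $\eps$, through a BSC of reliability $1/2$.

The variable $-\ln\Pr[X\mid Y]$ is a function of the noise with bounded differences. Its mean is at most $N^{1/2+\delta/3}$, by Proposition~\ref{p:loss} with $\delta/3$. List the codewords whose posterior probability given $Y$ is at least $\exp(-2N^{1/2+\delta/3})$. By McDiarmid's inequality, this list misses $X$ with probability $\exp(-\Omega(N^{2\delta/3}))$.

Choose the member of the list that is most likely given the extra looks alone. A member at distance more than $\beta N$ from $X$ does at least as well as $X$ with probability $\exp(-\Omega(\eps\beta N))$. This survives a union bound over the list. Finally, among all codewords within distance $\beta N$ of the chosen one, output the most likely given $Y$. By the Bhattacharyya bound and Lemma~\ref{l:klp}, this step adds at most $\exp(-N^{1/3})$ to the error probability. By Fano's inequality, the conditional entropy with extra looks is at most $\exp(-N^{\delta/2})$.

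It remains to trade the extra looks for capacity. Regard $F$ as a function of $p$ and $\eps$, and let $M$ be the extrinsic mean with extra looks. Then $-\partial_\eps F\le\E[J(1/2)-J(M/2)]\lesssim\E(1-M^2)$. The coordinates without an extra look give $-\partial_pF\gtrsim\E(1-M^2)$, as in Lemma~\ref{l:der}(i). So raising $p$ by $C\eps$ lowers $F$ at least as much as the extra looks do.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The block error probability is at most $H(X\mid Y)$. So it suffices to show that $NF(W)\le\exp(-N^{\delta/2})$ under the hypothesis of (a), and that $L(W)\le N^{-1/2+\delta}$ always. Suppose that one of these fails along a sequence with $m\to\infty$.

A larger RM code is a union of cosets of a smaller one. So $F$ increases with $r$ and $D$ decreases with $r$. For (a), we may therefore take the largest $r$ that satisfies the hypothesis. For (b), we may take the $r$ whose rate is closest to $I(W)$ on the same side. Then $|R-I(W)|=O(m^{-1/2})$. A spread of at least $\kappa$ keeps $I(W)$ away from $0$ and $\ln2$. So along a subsequence the assumptions of Section~\ref{sec:rm} hold.

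Lemma~\ref{l:family} gives $F(W)\le F(0,I(W))$, and hence $L(W)\le L(0,I(W))$. Lemma~\ref{l:block} and Proposition~\ref{p:loss} now give the two bounds, a contradiction.
\end{proof}

\section{Future work}

The main question left open is the unpunctured code on the BSC. By Lemma~\ref{l:bsc} and \eqref{eq:interp}, that case would imply all the others. Our method does not exclude a loss that appears only for channels of spread $o(1)$.

One would also like to remove the factor $N^\delta$, and to decide whether RM codes attain Strassen's constant on the Gaussian channel. Finally, efficient decoding of RM codes of constant rate near capacity remains open on channels that make errors.

\appendix
\section{Light codewords}\label{app:weights}

\begin{proof}[Proof of Lemma~\ref{l:klp}]
Both codes have degree $m/2+O(\sqrt m)$, so we treat $\RM(r,m)$. Let $c$ be a polynomial of weight in $(2^{-j-1}N,2^{-j}N]$, where $j\ge m^{0.51}-2$. Let $E$ be a random subspace of dimension $j-2$. For each point $u$, the sum $\sum_{e\in E}c(u+e)$ equals $c(u)$ with probability at least $3/4$. So $c$ is the pointwise majority of $O(m)$ such sums.

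Each sum is a polynomial of degree at most $r-j+2$ on a quotient of dimension $m-j+2$. This degree is at least $j/3$ below half the dimension. By Hoeffding's inequality, the polynomial has at most $4\cdot2^{-j}N\exp(-\Omega(m^{0.02}))$ coefficients. The subspace takes $m^2$ bits to describe, and $2^{-j}N\ge2^{m-r}\ge N^{0.4}$. So there are $\exp(o(2^{-j}N))$ codewords in this range of weights. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dual}]
Put $a=\exp(-m^{0.52}/3)$ and $\tau=e^{-m^{0.4}}$, and work on $\nu=\nu_{\theta,R}$, where $D=F\le a$. Given the reliabilities $t$, let $u$ be the density of the signs of $Y$ with respect to the uniform measure. Its Fourier coefficients are $t_c=\prod_{i\in\supp c}t_i$ at dual codewords $c$, and zero elsewhere.

Write $u=u_1+u_2$ with $u_1=u\,\one(u\le e^{2aN})$. Both parts are invariant under the code, so their Fourier transforms are supported on the dual. Let $\eta_t=\|u_2\|_1$. The value of $\ln u$ at the actual output is a function of the noise with bounded differences and mean $ND$. So $\E\eta_t\le\exp(-\Omega(a^2N))$.

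Let $\Lambda$ be the set of dual codewords of weight at most $\beta N$. Under $u$, the characters in $\Lambda$ have Gram matrix $(t_{c+c'})$. Its row sums are at most $2$, by Lemma~\ref{l:klp}. Since $0\le u_2\le u$, Cauchy--Schwarz gives $\sum_{c\in\Lambda}\hat u_2(c)^2\le2\eta_t$.

Now flip each sign with probability $\tau/2$, which turns $u,u_1$ into $u',u_1'$. Splitting the Fourier expansion at weight $\beta N$ gives
\[ \|u_1'-1\|_2^2\le4\eta_t+2\exp(-N^{1/3})+(1-\tau)^{2\beta N}e^{2aN}.\]
Since $a=o(\tau\beta)$ and $\|u'-u_1'\|_1=\eta_t$, we get $\E\|u'-1\|_1\le N^{-11}$. As $u'\le2^N$, we have $u'\ln u'\le(1+N)|u'-1|$. So $D(\nu^{1-\tau})\le N^{-10}$, and Lemma~\ref{l:der}(iv) finishes the proof.
\end{proof}

\section{Concentration of the empirical average}\label{app:conc}

\begin{proof}[Proof of Lemma~\ref{l:conc}]
Let $\Theta(z)=\ln\E_c\prod_i(1+c_iz_i)$, where $c$ is a uniform codeword. Then $\E\Theta(Z)=ND(\nu)$, and $\partial_i\Theta=M_i/(1+M_iz_i)$ is bounded. The Hessian of $\Theta$ is a covariance matrix minus a bounded diagonal matrix.

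Let $q$ and $q+\alpha q_\xi$ be the noise densities of $\nu$ and $\nu+\alpha\xi$. The increasing map that carries the first to the second is $z\mapsto z+\alpha u(z)+O(\alpha^2)$, where $u(z)=-q(z)^{-1}\int_{-t_*}^zq_\xi$. Let $Z'$ be the image of $Z$ under this map. By the Hessian bound,
\[ \Theta(Z')-\Theta(Z)\ge\alpha N\Lambda-C\alpha^2N,\qquad\Lambda=\frac1N\sum_iu(Z_i)\,\partial_i\Theta(Z).\]
By McDiarmid's inequality, the left side is $O(\alpha^2N)$ except with probability $\exp(-\Omega(\sqrt N))$. As $\Lambda$ is bounded, we get $\E[\Lambda\mid Y]\lesssim\alpha$ except with probability $N^{-2}$.

The conditional mean of the $i$th summand given $Y$ has the form $\lambda(M_i(Y),Y_i)$, where $\lambda$ is bounded and is Lipschitz in its first argument. Integration by parts in $Z_i$, followed by averaging over $X_i$, gives
\[ \E[\lambda(M_i,Y_i)\mid Y_{-i}]=\E\Big[\int\ln(1+X_iM_i(Y)z)\,q_\xi(z)\,dz\ \Big|\ Y_{-i}\Big]=\int J(M_it)\,\xi(dt).\]
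So $S=\E[\Lambda\mid Y]-Q$ is an average of bounded terms $\lambda_i$ with $\E[\lambda_i\mid Y_{-i}]=0$.

We bound $S$ in the manner of~\cite{Cha}. Let $S_i$ be $S$ with $Y_i$ set to $0$. By \eqref{eq:pair}, $|S-S_i|\lesssim e_i:=(1+\sum_j|s_{ij}|)/N\le1$. Moreover $\E e_i^2\lesssim\gamma:=K/N+N^{-2}$. Therefore
\[ \E S^4=\frac1N\sum_i\E[\lambda_i(S^3-S_i^3)]\lesssim\frac1N\sum_i\E[e_iS^2+e_i^3]\lesssim\sqrt{\gamma\,\E S^4}+\gamma.\]
So $\E S^4\lesssim\gamma$, and $\Pr[|S|>\alpha]\lesssim\alpha^{-4}\gamma$.
\end{proof}

\section{Near independence of a few bits}\label{app:indep}

\begin{proof}[Proof of Lemma~\ref{l:indep}]
Condition on $Y_{-S}$, write $\langle\cdot\rangle$ for the conditional mean, and let $a_i=\langle X_i\rangle$. Put $\Delta_S^2=\min\{1,\sum_{i\ne j\in S}\langle s_{ij}^2\rangle\}$. We may assume that $\Delta_S<1$.

Regard $s_{ij}$ as a function of the other outputs $z_l\in[-t_*,t_*]$, $l\in S\setminus\{i,j\}$. The normalizing factor $\langle\prod_l(1+X_lz_l)\rangle$ lies in $[C^{-n},2^n]$. Its square times $s_{ij}$ is a polynomial of degree at most $2$ in each variable. The supremum of such a polynomial on the box is at most $C^n$ times its $L^2$ norm, and the outputs have conditional density at least $C^{-n}$. So $|s_{ij}|\le C^n\Delta_S$ on the whole box.

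By \eqref{eq:pair}, it follows that $|M_i-a_i|\le C^n\Delta_S$ on the box. So the multilinear polynomial $\langle(X_i-a_i)\prod_{l\in S\setminus\{i\}}(1+X_lz_l)\rangle$ is at most $C^n\Delta_S$ in absolute value there. The same bound, with a larger $C$, then holds for its coefficients $\langle(X_i-a_i)X_{S'}\rangle$. The first claim follows by removing one factor of $X_S$ at a time. The second follows by expanding the likelihoods in Bayes' rule.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} E. Abbe and C. Sandon. A proof that Reed--Muller codes achieve Shannon capacity on symmetric channels. FOCS 2023. arXiv:2304.02509.
\bibitem{ASY} E. Abbe, A. Shpilka and M. Ye. Reed--Muller codes: theory and algorithms. \emph{IEEE Trans. Inf. Theory}, 2021.
\bibitem{AY} E. Abbe and M. Ye. Reed--Muller codes polarize. \emph{IEEE Trans. Inf. Theory}, 2020.
\bibitem{Ari} E. Ar\i kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inf. Theory}, 2009.
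\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES}, 1999.
\bibitem{BLRS} J. B\l asiok, P. Lou, A. Rosen and M. Sudan. Expanders meet Reed--Muller: easy instances of noisy $k$-XOR. arXiv:2604.04188.
\bibitem{BK} J. Bourgain and G. Kalai. Influences of variables and threshold intervals under group symmetries. \emph{Geom. Funct. Anal.}, 1997.
\bibitem{Cha} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields}, 2007.
\bibitem{EG} R. Eldan and R. Gross. Concentration on the Boolean hypercube via pathwise stochastic analysis. \emph{Invent. Math.}, 2022.
\bibitem{EKLM} R. Eldan, G. Kindler, N. Lifshitz and D. Minzer. Isoperimetric inequalities made simpler. arXiv:2204.06686.
\bibitem{GRY} V. Guruswami, A. Riazanov and M. Ye. Ar\i kan meets Shannon: polar codes with near-optimal convergence to channel capacity. STOC 2020. arXiv:1911.03858.
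\bibitem{GX} V. Guruswami and P. Xia. Polar codes: speed of polarization and polynomial gap to capacity. FOCS 2013. arXiv:1304.4321.
\bibitem{HAU} S. H. Hassani, K. Alishahi and R. Urbanke. Finite-length scaling for polar codes. \emph{IEEE Trans. Inf. Theory}, 2014.
\bibitem{HKOPU} H. Hassani, S. Kudekar, O. Ordentlich, Y. Polyanskiy and R. Urbanke. Almost optimal scaling of Reed--Muller codes on BEC and BSC channels. ISIT 2018. arXiv:1801.09481.
\bibitem{KLP} T. Kaufman, S. Lovett and E. Porat. Weight distribution and list-decoding size of Reed--Muller codes. \emph{IEEE Trans. Inf. Theory}, 2012.
\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. Pfister, E. \c Sa\c so\u glu and R. Urbanke. Reed--Muller codes achieve capacity on erasure channels. \emph{IEEE Trans. Inf. Theory}, 2017.
\bibitem{KKMPU} S. Kudekar, S. Kumar, M. Mondelli, H. Pfister and R. Urbanke. Comparing the bit-MAP and block-MAP decoding thresholds of Reed--Muller codes on BMS channels. ISIT 2016.
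\bibitem{LHHH} I. Land, S. Huettinger, P. Hoeher and J. Huber. Bounds on information combining. \emph{IEEE Trans. Inf. Theory}, 2005.
\bibitem{Led} M. Ledoux. Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.}, 1994.
\bibitem{MMRU} C. M\'easson, A. Montanari, T. Richardson and R. Urbanke. The generalized area theorem and some of its consequences. \emph{IEEE Trans. Inf. Theory}, 2009.
\bibitem{MHU} M. Mondelli, S. H. Hassani and R. Urbanke. From polar to Reed--Muller codes: a technique to improve the finite-length performance. \emph{IEEE Trans. Commun.}, 2014.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{PR} H. Pfister and G. Reeves. From symmetry to capacity: nested codes on binary memoryless symmetric channels. arXiv:2504.15394.
\bibitem{RP} G. Reeves and H. Pfister. Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity. \emph{IEEE Trans. Inf. Theory}, 2024.
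\bibitem{Str} V. Strassen. Asymptotische Absch\"atzungen in Shannons Informationstheorie. \emph{Trans. Third Prague Conf. Information Theory}, 1962.
\bibitem{SSZ} I. Sutskover, S. Shamai and J. Ziv. Extremes of information combining. \emph{IEEE Trans. Inf. Theory}, 2005.
\bibitem{Tal} M. Talagrand. On boundaries and influences. \emph{Combinatorica}, 1997.
\end{thebibliography}
\end{document}
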